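\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}

\begin{document}

\title[State-Dependent L\'evy Kernels]{On Uniqueness and $L_p$-Solvability
for Degenerate Equations with State-Dependent L\'evy Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Degenerate integro-differential equation, comparison principle,
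martingale problem, Bessel potential spaces}
\subjclass[2020]{Primary 45K05, 35D40; Secondary 35B65, 60J76}

\begin{abstract}
Parabolic equations with a state-dependent L\'evy kernel
$a_t(x,z)|z|^{-d-\alpha}dz$ are studied without any ellipticity condition.
If $a$ is bounded and $\sqrt a$ is Lipschitz in $x$, the comparison principle
for Bellman--Isaacs equations is proved for $\alpha\le3/2$. For $\alpha<3/2$,
linear equations with smooth coefficients are solved in Bessel potential spaces
without loss of derivatives. The order $3/2$ is critical. Above it,
comparison, solvability and uniqueness for the martingale problem can all fail,
even when $a$ is infinitely differentiable in $x$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{lin}
\partial_tu_t(x)=\cA_tu_t(x)+f_t(x),\qquad u_0=\psi,
\end{equation}
on $[0,T]\times\bR^d$, where $\cA_t=\cL_t+\cN_t+\cK_t$. The first summand
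$\cL_t=q^{ij}_tD_{ij}+b^i_tD_i$ is a possibly degenerate diffusion operator.
With $J^z\varphi(x)=\varphi(x+z)-\varphi(x)-z\cdot D\varphi(x)$, the other two are
$$
\cN_t\varphi(x)=\int_ZJ^{\eta_{t,z}(x)}\varphi(x)\,\mu(dz),\qquad
\cK_t\varphi(x)=\int_{\bR^d}J^z\varphi(x)\,a_t(x,z)\,\nu(dz).
$$
Here $\mu$ is a $\sigma$-finite measure on a countably generated measurable
space $Z$, and
$$
\nu(dz)=|z|^{-d-\alpha}dz,\qquad 1<\alpha<2.
$$
In the L\'evy--It\^o operator $\cN$ the state $x$ changes the size of the jumps.
In $\cK$, which is our main object, it changes their intensity. The density
$a\ge0$ need not be symmetric or continuous in $z$, and it may vanish on large
sets. We also treat the Bellman--Isaacs equation
\begin{equation}\label{isaacs}
\partial_tu=\sup_{\pi}\inf_{\pi'}
\big(\cK^{\pi\pi'}_tu+b^{\pi\pi'}_t\cdot Du+f^{\pi\pi'}_t\big),
\end{equation}
where $\pi,\pi'$ range over arbitrary nonempty sets.

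For degenerate diffusions, smoothness of the coefficients in $x$ is enough for
uniqueness and for the propagation of regularity. We ask whether the same holds
for state-dependent L\'evy kernels of order greater than one. The answer depends
on the order. Theorem \ref{thm comp} gives the comparison principle for
\eqref{isaacs} when $\alpha\le3/2$. Theorem \ref{thm Lp} solves \eqref{lin} in
Bessel potential spaces when $\alpha<3/2$, and for all $\alpha<2$ when the kernel
is symmetric. Theorem \ref{thm ex} gives counterexamples for every $\alpha>3/2$.
It also shows that, for singular L\'evy measures, comparison can fail at every
order above one with smooth time-independent coefficients.

The linear theory follows the scheme of Gy\"ongy and Wu \cite{GW} and
De Le\'on-Contreras, Gy\"ongy and Wu \cite{DGW}. One differentiates
$|D^nu|_{L_p}^p$ in time. The leading jump term then splits into an integral that
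cancels to second order in the jump and a convexity defect of the right sign.
The estimates are first obtained for $p=2^k$, and interpolation of the solution
operator gives the other exponents. For $\cK$ there is in addition an unbounded
commutator, and we use the convexity defect to absorb it. The defect does not
see a wave whose period divides the jumps. But if the available jumps fill a
proportion $\theta$ of a dyadic shell, a proportion $\theta^3$ of the full
dissipation remains. This cubic law produces the order $3/2$. A pointwise form
of it, with a concave power of $|x-y|$ in place of $|D^nu|^p$, gives the
comparison principle.

The classical theory of degenerate diffusions is presented in \cite{OR} and
\cite{SV}, and its $L_p$ version in \cite{GGK}. The papers \cite{DGW} and
\cite{GW} extend the latter to jumps of L\'evy--It\^o form. The comparison
theorems of Jakobsen and Karlsen \cite{JK} and Barles and Imbert \cite{BI} also
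require this form, and the case of general $x$-dependent L\'evy measures has
remained a well-known open problem. The closest results known to us are
\cite{MS} and \cite{GMS}. Mou and \'Swi\k{e}ch \cite{MS} admit such measures, but
use regularity of the solutions as an input. Guillen, Mou and \'Swi\k{e}ch
\cite{GMS} prove comparison when the measure is Lipschitz in $x$ for an optimal
transport metric. For densities that are merely Lipschitz in $x$, this covers
orders below one. Kallsen and Kr\"uhner \cite{KK} give analytic symbols whose
martingale problem has several solutions. In our examples, by contrast, only a
smooth intensity varies with $x$. We are not aware of an earlier comparison or
solvability theorem for general degenerate kernels of order above one.

Several other ideas are borrowed. Coupling L\'evy measures in the doubling of
variables is due to \cite{GMS}. Concave penalisation comes from Ishii and Lions
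\cite{IL}; see \cite{BCI} for nonlocal equations. The examples use the plane wave
solutions familiar from affine processes, and the second one adapts the
finite-time mixing cascade of Depauw \cite{D}.

We end this section with notation. Repeated indices are summed, and
$I^z\varphi=\varphi(\cdot+z)-\varphi$. The vector $D^nu$ consists of all
$D_\gamma u=D_{\gamma_1}\cdots D_{\gamma_n}u$ with $\gamma\in\{1,\dots,d\}^n$.
The Sobolev and Bessel potential spaces on $\bR^d$ are $W^n_p$ and $H^s_p$.
The letter $N$ stands for constants that may change from line to line.

\section{Formulation of the results}

Fix $K\ge1$. All coefficients are measurable, and $0\le a\le1$ throughout. Any
other bound on $a$ is reduced to this one by rescaling time.

\begin{assumption}\label{as lin}
For some integer $m\ge3$, the functions $a$, $q^{ij}$, $b^i$ and $\eta$ are $m$
times continuously differentiable in $x$, and for $k=0,\dots,m$
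$$
|D^ka|,\ |D^kq|,\ |D^kb|\le K,\qquad |D^k\eta_{t,z}|\le\bar\eta(z)\le K,
\qquad\int_Z\bar\eta^2\,d\mu\le K.
$$
The matrix $q$ is symmetric and nonnegative, and
$|\det(\mathbb I+\theta D\eta)|\ge K^{-1}$ for $\theta\in[0,1]$.
\end{assumption}

\begin{definition}
An \emph{$L_p$-solution} of \eqref{lin} is a function $u\in C([0,T],L_p)$, bounded
in $W^2_p$, such that $u_t=\psi+\int_0^t(\cA_su_s+f_s)\,ds$ for all $t\in[0,T]$.
\end{definition}

\begin{theorem}\label{thm Lp}
Let Assumption \ref{as lin} hold. Suppose that $\alpha<3/2$, or that $a$ is even
in $z$. Let $p\in[2,\infty)$, $\psi\in W^m_p$ and $f\in L_p([0,T],W^m_p)$. Then
\eqref{lin} has exactly one $L_p$-solution. It belongs to $C([0,T],H^s_p)$ for
$s<m$, and
\begin{equation}\label{main}
\sup_{t\le T}|u_t|^p_{H^s_p}\le N|\psi|^p_{H^s_p}+N\int_0^T|f_t|^p_{H^s_p}\,dt,
\qquad 0\le s\le m,
\end{equation}
where $N$ depends only on $d,\alpha,m,p,s,K,T$.
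\end{theorem}

\begin{corollary}\label{cor}
Under the conditions on the coefficients in Theorem \ref{thm Lp}, the martingale
problem for $(\cA_t,C_0^\infty)$ has at most one c\`adl\`ag solution from each
starting time and point.
\end{corollary}

For \eqref{isaacs} less smoothness is needed.

\begin{assumption}\label{as nl}
There is a modulus of continuity $\omega$ such that, for all $\pi,\pi'$
(omitted from the notation), $|b|\le K$, $|f|\le K$ and
\begin{gather*}
\big|\sqrt{a_t(x,z)}-\sqrt{a_t(y,z)}\big|+|b_t(x)-b_t(y)|\le K|x-y|,\\
|a_t(x,z)-a_s(x,z)|+|b_t(x)-b_s(x)|+|f_t(x)-f_s(y)|\le\omega(|t-s|+|x-y|).
\end{gather*}
\end{assumption}

We use the standard notion of viscosity solution, as in \cite{BI}.

\begin{definition}\label{def visc}
A bounded upper semicontinuous function $u$ on $[0,T)\times\bR^d$ is a
\emph{subsolution} of \eqref{isaacs} if the following holds. Let $\varphi\in C^2$,
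$\kappa>0$, $t\in(0,T)$, and let $u-\varphi$ attain at $(t,x)$ its maximum over
$I\times\{y:|y-x|<\kappa\}$ for some open interval $I\ni t$. Then, at $(t,x)$,
\begin{multline*}
\partial_t\varphi\le\sup_\pi\inf_{\pi'}\Big\{
\int_{|z|<\kappa}J^z\varphi\,a\,d\nu\\
+\int_{|z|\ge\kappa}(I^zu-z\cdot D\varphi)\,a\,d\nu+b\cdot D\varphi+f\Big\}.
\end{multline*}
Supersolutions are defined symmetrically, and a \emph{viscosity solution} is both.
\end{definition}

\begin{theorem}\label{thm comp}
Let Assumption \ref{as nl} hold and let $\alpha\le3/2$. If $u$ is a subsolution
and $v$ is a supersolution of \eqref{isaacs} with $u_0\le v_0$, then $u\le v$ on
$[0,T)\times\bR^d$.
\end{theorem}

\begin{theorem}\label{thm ex}
\begin{enumerate}[(i)]
\item Let $d\ge1$, $3/2<\alpha<2$ and $T=1$. There is a density $a$ that satisfies
Assumption \ref{as nl} and has bounded $x$-derivatives of all orders, such that
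comparison fails for $\partial_tu=\cK_tu$. For some $\psi\in C_0^\infty$ this
equation has no viscosity solution with $u_0=\psi$, so the conclusion of
Theorem \ref{thm Lp} fails for $p>d$. For some $t_*>0$, the martingale problem
for $(\cK_{t_*-t})_{0\le t\le t_*}$ has two solutions starting from the origin.
\item There are points $z_j\in\bR^3$ and smooth functions $k_j\ge0$ on $\bR^3$ with
$$
\sum_j|z_j|^{\gamma}\sup|D^lk_j|<\infty\qquad\text{for all }\gamma>1,\ l\ge0,
$$
such that comparison fails for $\partial_tu=-D_3u+\sum_jk_jJ^{z_j}u$ with $T=2$.
\end{enumerate}
\end{theorem}

In (ii), Definition \ref{def visc} is used with $\sum_jk_j(x)\delta_{z_j}$ in place
of $a\,d\nu$.

\begin{remark}
The density in (i) depends on time. We do not determine the critical order within
the smaller class of time-independent densities. We also leave open whether
\eqref{main} holds for nonsymmetric kernels at $\alpha=3/2$.
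\end{remark}

\section{Preliminaries}

For an operator $\cA$ and $u\in W^{n+2}_p$ put
$$
Q_{n,p}(\cA,u)=p\int_{\bR^d}|D^nu|^{p-2}D^nu\cdot D^n\cA u\,dx.
$$
The next statement is the deterministic case of Lemma 3.1, Propositions 5.1 and
5.2, and Theorem 2.1 in \cite{GW}. Its ingredients come from \cite{GGK} and
\cite{DGW}.

\begin{theorem}\label{thm GW}
Let Assumption \ref{as lin} hold, let $p\ge2$, and let $0\le n\le m$ be an integer.
\begin{enumerate}[(i)]
\item The operators $\cL_t+\cN_t$ are uniformly bounded from $W^{n+2}_p$ to
$W^n_p$. If $n=0$, or if $p=2^k$ with an integer $k\ge1$, then
$Q_{n,p}(\cL_t+\cN_t,u)\le N(d,m,p,K)|u|^p_{W^n_p}$.
\item If $a=0$, then for $\psi\in W^m_p$ and $f\in L_p([0,T],W^m_p)$ problem
\eqref{lin} has a unique $L_p$-solution, and \eqref{main} holds with $s=m$.
\end{enumerate}
\end{theorem}

We need some standard inequalities for vectors $v,w$ and $p\ge2$. Write
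$F(v)=|v|^{p/2-1}v$ and $\Sigma=|v|+|w|$. Then
\begin{gather}
N^{-1}\Sigma^{p/2-1}|w-v|\le|F(w)-F(v)|\le N\Sigma^{p/2-1}|w-v|,\label{v1}\\
|w|^p-|v|^p-p|v|^{p-2}v\cdot(w-v)\ge c_p|F(w)-F(v)|^2,\label{v2}\\
\big||w|^{p-2}w-|v|^{p-2}v\big|\le N\Sigma^{p/2-1}|F(w)-F(v)|,\label{v3}
\end{gather}
with positive $N$ and $c_p$ depending only on $p$. Also, Taylor's formula and
$a\ge0$ show that under Assumption \ref{as lin}
\begin{equation}\label{sqrt}
|Da|^2\le2Ka.
\end{equation}
In particular $\sqrt a$ is $K$-Lipschitz in $x$.

The exponent $3/2$ enters through the following observation.

\begin{lemma}\label{lem cubic}
Let $S$ be an interval, $c:S\to[0,1]$ a Borel function, $s_0\in\bR$ and $\theta>0$.
Then
$$
\int_S\big(\theta c(s)-c^2(s)(s-s_0)^2\big)\,ds\le2\theta^{3/2}.
$$
\end{lemma}

\begin{proof}
The integrand is at most $\min\{\theta,\theta^2/(4(s-s_0)^2)\}$, whose integral
over $\bR$ is $2\theta^{3/2}$.
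\end{proof}

\begin{lemma}\label{lem fourier}
Let $c:[\rho,2\rho]\to[0,1]$ be a Borel function with mean value $\bar c$. For
vector-valued $W\in L_2(\bR)$ and $|h|\le2\rho$,
$$
\bar c^{\,3}|I^hW|_{L_2}^2\le\frac N\rho\int_\rho^{2\rho}c^2(s)|I^sW|^2_{L_2}\,ds
$$
with an absolute constant $N$.
\end{lemma}

\begin{proof}
By Plancherel's theorem it suffices to show that, for $\xi>0$,
$$
e:=\frac1\rho\int_\rho^{2\rho}c^2(s)\operatorname{dist}^2(s\xi,2\pi\mathbb Z)\,ds
\ge N^{-1}\bar c^{\,3}\min(1,\rho\xi)^2.
$$
If $\rho\xi\le1$, the distance equals $s\xi$, and
$e\ge(\rho\xi)^2\bar c^{\,2}\ge(\rho\xi)^2\bar c^{\,3}$.
If $\rho\xi>1$, then $[\rho\xi,2\rho\xi]$ meets at most $3\rho\xi$ of the intervals
$[2\pi k-\pi,2\pi k+\pi)$. Apply Lemma \ref{lem cubic} on each of them, in the
variable $s\xi$. This gives $\theta\bar c-e\le6\theta^{3/2}$. The choice
$\theta=(\bar c/12)^2$ yields $e\ge\bar c^{\,3}/288$.
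\end{proof}

\section{$L_p$ estimates}

In this section Assumption \ref{as lin} is in force, $t$ is fixed, and
$\sigma=\sqrt a$. For vector-valued $V\in L_2$ set
$$
\mathcal E(V)=\int_{|z|<1/2}\int_{\bR^d}a(x,z)|I^zV(x)|^2\,dx\,\nu(dz).
$$

\begin{lemma}\label{lem absorb}
Let $\alpha<3/2$. For each $\varepsilon>0$ there is
$N_\varepsilon=N(\varepsilon,d,\alpha,K)$ such that, for all $\vartheta\in[0,1]$,
$$
\int_{|z|<1/2}\int_{\bR^d}\sigma\,|z|\,|V|\,|I^{\vartheta z}V|\,dx\,\nu(dz)
\le\varepsilon\mathcal E(V)+N_\varepsilon|V|^2_{L_2}.
$$
\end{lemma}

\begin{proof}
In polar coordinates $z=se$ we have $\nu(dz)=s^{-1-\alpha}ds\,de$. Fix $e$ and
restrict $x$ to a line parallel to $e$. It is enough to prove that, for
$0<\rho\le1/4$,
\begin{multline}\label{shell}
\frac1\rho\int_\rho^{2\rho}\!\!\int_\bR\sigma s|V||I^{\vartheta s}V|\,dx\,ds\\
\le\frac{N\varepsilon}\rho\int_\rho^{2\rho}\!\!\int_\bR\sigma^2|I^sV|^2\,dx\,ds
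+N_\varepsilon\rho^{3/2}|V|^2_{L_2(\bR)}.
\end{multline}
Indeed, we can then multiply by $\rho^{-\alpha}$, sum over $\rho=2^{-j}$, $j\ge2$,
and integrate over lines and directions. The series $\sum\rho^{3/2-\alpha}$
converges because $\alpha<3/2$.

Divide $\bR$ into intervals $S$ of length $\ell=\sqrt\rho\ge2\rho$. Write $kS$ for
the concentric interval of length $k\ell$. For a fixed $S$ let $\chi$ be a
$[0,1]$-valued $\ell^{-1}$-Lipschitz function that equals $1$ on $3S$ and
vanishes outside $5S$. Put
\begin{gather*}
W=\chi V,\qquad c(s)=\inf_{x\in7S}\sigma(x,s),\qquad Y=|V|_{L_2(7S)},\\
\Delta=\sup_{|h|\le2\rho}|I^hW|_{L_2}\le2Y,\qquad
E=\frac1\rho\int_\rho^{2\rho}\!\!\int_{7S}\sigma^2|I^sV|^2\,dx\,ds.
\end{gather*}
On $S$ we have $\sigma\le c+7K\ell$ and $I^{\vartheta s}V=I^{\vartheta s}W$. Hence
$S$ contributes at most
\begin{equation}\label{loss}
2\rho(\bar c+7K\ell)Y\Delta\le2\rho\bar cY\Delta+N\rho^{3/2}Y^2
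\end{equation}
to the left side of \eqref{shell}. If $\bar c\le\sqrt\rho/\varepsilon$, this is at
most $N_\varepsilon\rho^{3/2}Y^2$.

Suppose that $\bar c>\sqrt\rho/\varepsilon$. Since
$I^sW=\chi I^sV+V(\cdot+s)I^s\chi$, $|I^s\chi|\le2\sqrt\rho$ and $c^2\le c$,
Lemma \ref{lem fourier} gives $\bar c^{\,3}\Delta^2\le N(E+\bar c\rho Y^2)$. Thus
$$
2\rho\bar cY\Delta\le\sqrt\rho\,\bar c^{\,2}\Delta^2+\rho^{3/2}Y^2
\le N\frac{\sqrt\rho}{\bar c}E+N\rho^{3/2}Y^2
\le N\varepsilon E+N\rho^{3/2}Y^2.
$$
The intervals $7S$ have bounded overlap, so summing \eqref{loss} over $S$ proves
\eqref{shell}.
\end{proof}

\begin{proposition}\label{prop Q}
Suppose that $\alpha<3/2$, or that $a$ is even in $z$. For $p\ge2$, integers
$0\le n\le m$ and $u\in W^{n+2}_p$,
$$
Q_{n,p}(\cK,u)\le N(d,\alpha,m,p,K)|u|^p_{W^n_p}.
$$
\end{proposition}

\begin{proof}
The jumps with $|z|\ge1/2$ give a bounded operator on $W^n_p$ plus a drift. The
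drift is estimated by Leibniz's rule and one integration by parts. So we may
assume that $a=0$ for $|z|\ge1/2$.

Let $v=D^nu$ and $V=F(v)$. Then $V\in W^1_2$, so $\mathcal E(V)<\infty$. By
Leibniz's rule, $D_\gamma(aJ^zu)$ is a sum of three kinds of terms.

\emph{No derivative falls on $a$.} By \eqref{v2},
$$
p|v|^{p-2}v\cdot J^zv\le J^z|v|^p-c_p|I^zV|^2.
$$
Translation and integration by parts give
$$
\int a\,J^z|v|^p\,dx=\int|v|^pJ^{-z}a(\cdot,z)\,dx\le N|z|^2|v|_{L_p}^p.
$$
So these terms contribute at most $N|v|^p_{L_p}-c_p\mathcal E(V)$.

\emph{At least two derivatives fall on $a$.} Then $J^z$ acts on a derivative of $u$
of order at most $n-2$, and the result has $L_p$-norm at most $N|z|^2|u|_{W^n_p}$.
By H\"older's inequality the contribution is at most $N|u|^p_{W^n_p}$.

\emph{One derivative falls on $a$.} We must estimate finitely many terms
$$
R=\int\!\!\int G\,D_ia\,J^zu'\,dx\,\nu(dz),
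$$
where $G=|v|^{p-2}D_\gamma u$ and $u'$ is a derivative of $u$ of order $n-1$.
It remains to prove that for every $\varepsilon>0$
\begin{equation}\label{R}
|R|\le\varepsilon\mathcal E(V)+N_\varepsilon|v|^p_{L_p}.
\end{equation}
Taylor's formula gives $|J^zu'|\le|z|\int_0^1|I^{\vartheta z}v|\,d\vartheta$. By
\eqref{v1} and \eqref{sqrt},
$$
|G\,D_ia\,J^zu'|\le N\sigma|z||V|\int_0^1|I^{\vartheta z}V|\,d\vartheta.
$$
For $\alpha<3/2$, \eqref{R} now follows from Lemma \ref{lem absorb}.

If $a$ is even in $z$, we may replace $J^z$ by $(I^z+I^{-z})/2$. Translating in $x$,
$$
R=-\frac12\int\!\!\int I^z(GD_ia)\,I^zu'\,dx\,\nu(dz).
$$
By \eqref{v3} and \eqref{sqrt},
$$
|I^z(GD_ia)|\le N\sigma|I^zV|\big(|v|+|v(\cdot+z)|\big)^{p/2-1}
+N|z||v(\cdot+z)|^{p-1}.
$$
Since $|I^zu'|_{L_p}\le|z||v|_{L_p}$, the inequalities of Young and H\"older give
\eqref{R} for every $\alpha<2$.
\end{proof}

\section{A pointwise estimate}

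For $\varepsilon\in(0,1]$ and $\beta\in[5/8,7/8]$ let
$R(h)=(\varepsilon^2+|h|^2)^{1/2}$ and $\phi=R^\beta$.

\begin{proposition}\label{prop couple}
Let $\alpha\le3/2$ and $r=|h|\le1$. Let $\sigma_1,\sigma_2:\bR^d\to[0,1]$ be Borel
functions that vanish near the origin and satisfy $|\sigma_1-\sigma_2|\le Kr$. Let
$U,V$ be Borel functions of at most linear growth with $U(0)=V(0)=0$ and
\begin{equation}\label{UV}
U(z)-V(z')\le J^{z-z'}\phi(h)\qquad\text{for all }z,z'\in\bR^d.
\end{equation}
Then, with $N_0=N_0(d,\alpha,K)$,
$$
\int(U\sigma_1^2-V\sigma_2^2)\,d\nu\le N_0\big(2-\log R(h)\big)\phi(h)
+N_0\varepsilon^{1/8}.
$$
\end{proposition}

\begin{proof}
Write $R=R(h)$, $\phi=\phi(h)$, $c=\min(\sigma_1,\sigma_2)$ and
$w(z)=\min(|z|^2/R^2,|z|/R)$. Then
$$
|J^z\phi(h)|\le N\phi\,w(z),\qquad\int w\,d\nu=NR^{-\alpha}.
$$
The first bound follows from Taylor's formula for $|z|\le R/2$, and from
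$R(h+z)\le3|z|$ otherwise. Moreover $0\le\sigma_i^2-c^2\le2Krc+K^2r^2$. Using
\eqref{UV} with $z'=0$ and with $z=0$, and $r^2R^{-\alpha}\le1$, we obtain
\begin{equation}\label{split}
\int(U\sigma_1^2-V\sigma_2^2)\,d\nu
\le\int\big((U-V)c^2+N\phi\,rwc\big)\,d\nu+N\phi.
\end{equation}
By \eqref{UV}, $U\le V$. If $r<8\varepsilon$, the integral on the right is therefore
at most $NR^{\beta+1-\alpha}\le N\varepsilon^{1/8}$, and we are done.

Let $r\ge8\varepsilon$, so that $r\le R\le2r$. For $y\in[r/2,3r/2]$,
$$
\frac{d^2}{dy^2}(\varepsilon^2+y^2)^{\beta/2}
=\beta(\varepsilon^2+y^2)^{\beta/2-2}\big(\varepsilon^2-(1-\beta)y^2\big)
\le-2c_0\phi\,r^{-2}
$$
with an absolute constant $c_0>0$. Hence
\begin{equation}\label{concave}
U(z)-V(z')\le-c_0\phi\,r^{-2}|z-z'|^2
\end{equation}
whenever $z-z'$ is parallel to $h$ and $|z-z'|\le r/2$.

Take a grid of cubes of side $r/2$ with one axis parallel to $h$. Among these cubes
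and their dyadic subcubes select the maximal ones satisfying
$\operatorname{diam}Q\le\operatorname{dist}(0,Q)$. They tile $\bR^d$ up to a null
set. If $Q$ is selected, has side $\ell$ and lies at distance $\rho$ from the
origin, then
$$
\rho\le|z|\le2\rho\ \text{ on }Q,\qquad
N^{-1}\min(r,\rho)\le\ell\le\min(r/2,\rho).
$$
It follows that $rw\le N\ell^2r^{-2}\max(r,\rho)$ on $Q$.

Slice $Q$ into segments $S$ of length $\ell$ parallel to $h$. On $S$ consider the
measure $dM=c^2|z|^{-d-\alpha}ds$, where $ds$ is length. Segments with $M(S)=0$
contribute nothing to the integral on the right of \eqref{split}. Otherwise let
$\bar z$ be the barycentre of $M$. Integrating \eqref{concave} against
$M\otimes M/M(S)$ gives
$$
\int_S(U-V)\,dM\le-2c_0\phi\,r^{-2}\int_S|z-\bar z|^2\,dM.
$$
Thus, with a constant $c_1>0$ and $\theta=N\max(r,\rho)$, the contribution of $S$ is
at most
$$
c_1\phi\,\rho^{-d-\alpha}\frac{\ell^2}{r^2}
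\int_S\Big(\theta c-c^2\frac{|z-\bar z|^2}{\ell^2}\Big)ds
\le c_1\phi\,\rho^{-d-\alpha}\frac{\ell^2}{r^2}\,\ell\min(\theta,2\theta^{3/2}),
$$
by Lemma \ref{lem cubic}. Integrate over the slices and sum over the cubes. The
integral on the right of \eqref{split} is then at most
$$
N\phi\Big(r^{-1/2}\int_{|z|<r}|z|^2d\nu+\int_{r\le|z|<1}|z|^{3/2}d\nu
+\int_{|z|\ge1}|z|\,d\nu\Big)\le N\phi\,(1-\log r),
$$
because $1<\alpha\le3/2$. Since $r\ge R/2$, the proof is complete.
\end{proof}

\section{Proofs of the main results}

\subsection{Uniqueness of the $L_p$-solution}
If $u$ is an $L_p$-solution, then $|u_t|_{L_p}^p$ is absolutely continuous, with
derivative
$$
Q_{0,p}(\cA_t,u_t)+p\int|u_t|^{p-2}u_tf_t\,dx.
$$
Theorem \ref{thm GW}(i), Proposition \ref{prop Q} and Gronwall's lemma show that
every $L_p$-solution satisfies \eqref{main} with $s=0$, for every $p\ge2$ and
$f\in L_p([0,T],L_p)$. This proves uniqueness.

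\subsection{A priori estimates}
For small $\kappa>0$ define $\cA^\kappa$ by mollifying all coefficients in $x$ at
scale $\kappa$ and removing the jumps with $|z|<\kappa$ from $\cK$. Assumption
\ref{as lin} remains true with a constant independent of $\kappa$, because
$D\eta$ changes by $O(\kappa)$. It also holds for every $m$, with constants
depending on $m$ and $\kappa$. Evenness of $a$ is preserved.

The truncated operator $\cK$ is a smooth drift plus an operator bounded on every
$W^n_p$. Let $\psi$ and $f$ be smooth and compactly supported. By Theorem
\ref{thm GW}(ii) and successive approximation, the problem with $\cA^\kappa$ has a
solution $u^\kappa$ that is bounded in every $W^n_2$. By Sobolev's embedding it is
an $L_p$-solution bounded in every $W^n_p$, $p\ge2$.

Let $p=2^k$ and $n\le m$. Differentiate $\sum_{j\le n}|D^ju^\kappa_t|_{L_p}^p$ in
$t$, and apply Theorem \ref{thm GW}(i), Proposition \ref{prop Q} and Gronwall's
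lemma. This gives \eqref{main} for $u^\kappa$ with $s=n$, uniformly in $\kappa$.
Thus the solution operator $(\psi,f)\mapsto u_t^\kappa$ extends to a bounded map
$$
W^n_p\times L_p([0,T],W^n_p)\to W^n_p,\qquad p=2^k,\quad n=0,\dots,m,
$$
with norm bounded uniformly in $t$ and $\kappa$. The spaces $H^s_p$ and
$L_p([0,T],H^s_p)$ form complex interpolation scales in $(s,1/p)$, and
$H^n_p=W^n_p$; see \cite[1.18.4, 2.4.2]{T}. Interpolating first in $p$ and then in
$s$, we obtain \eqref{main} for $u^\kappa$, for all $p\ge2$ and $s\in[0,m]$. By
density, $u^\kappa$ exists and obeys these bounds for all the data allowed in
Theorem \ref{thm Lp}.

\subsection{Existence of the $L_p$-solution}
As $\kappa\to0$, $\cA_t^\kappa\to\cA_t$ in the norm of operators from $W^2_p$ to
$L_p$, uniformly in $t$. For $\cL$ this is clear, and for $\cK$ it follows from
$|J^z\varphi|_{L_p}\le N|z|^2|\varphi|_{W^2_p}$. For $\cN$, let $\eta'$ be the
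mollification of $\eta$ and $\eta_\vartheta=\vartheta\eta+(1-\vartheta)\eta'$. Then
$$
J^\eta\varphi-J^{\eta'}\varphi=\int_0^1\!\!\int_0^1
D_{ij}\varphi(x+\theta\eta_\vartheta)\,\eta_\vartheta^i(\eta-\eta')^j
\,d\theta\,d\vartheta.
$$
For small $\kappa$ the maps $x+\theta\eta_\vartheta$ are proper and have Jacobians
bounded away from zero, so they are diffeomorphisms. The $L_p$-norm of the last
expression is therefore at most $N\kappa\bar\eta^2|\varphi|_{W^2_p}$.

Now $u^\kappa$ solves \eqref{lin} with free term $f+(\cA^\kappa-\cA)u^\kappa$, and
the added term tends to zero in $L_p$, uniformly in $t$. By the estimate with
$s=0$, the family $u^\kappa$ is Cauchy in $C([0,T],L_p)$. It is bounded in $W^m_p$,
so by the interpolation inequality it converges in $C([0,T],H^s_p)$ for all $s<m$.
Since $m\ge3$, the limit solves \eqref{lin}. It satisfies \eqref{main} by weak lower
semicontinuity. Theorem \ref{thm Lp} is proved.

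\begin{proof}[Proof of Corollary \ref{cor}]
Fix $t_1\le T$, $\psi\in C_0^\infty$ and $p>\max(d,2)$. Solve \eqref{lin} on
$[0,t_1]$ with the operators $\cA_{t_1-t}$ and $f=0$. For $2+d/p<s<3$ the solution
$u$ is continuous with values in $H^s_p$, which lies in the closure of $C_0^\infty$
in $C^2_b$. Hence $u_{t_1-t}(X_t)$ is a martingale for any solution $X$ of the
martingale problem starting from $(t_0,x)$. This gives
$E\psi(X_{t_1})=u_{t_1-t_0}(x)$. So the one-dimensional distributions are unique for
every starting time and point. By the usual conditioning argument
\cite[Theorem 4.4.2]{EK}, the law of $X$ is unique.
\end{proof}

\subsection{The comparison principle}
Put $\Lambda=N_0+K$. By iteration in time we may assume $T\le1/(4\Lambda)$. Let
$\langle x\rangle=(1+|x|^2)^{1/2}$ and suppose that $u>v$ somewhere. Then there is
$\delta>0$ such that, for all small $\lambda>0$,
$$
M:=\sup_{t,x}\Big(u_t(x)-v_t(x)-\frac\delta{T-t}-\lambda\langle x\rangle\Big)>0.
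$$
Define
$$
\Phi(t,h)=\varepsilon^{-1/16}e^{2\Lambda t}R(h)^{7/8-\Lambda t},
\qquad\text{so that}\quad\partial_t\Phi=\Lambda(2-\log R)\Phi.
$$
For small $\varepsilon$ and $0<\iota\le\varepsilon$, the function
$$
u_t(x)-v_s(y)-\Phi(t,x-y)-\frac{(t-s)^2}\iota-\frac\delta{T-t}
-\lambda\langle x\rangle
$$
attains its maximum at some point $(t,s,x,y)$. As $\varepsilon\to0$ we have
$\Phi(\cdot,0)\to0$ uniformly, so the maximum is at least $M-o(1)$. Since $u$ and
$v$ are bounded, $x$ stays bounded, $t$ stays away from $T$,
$|t-s|=O(\sqrt\iota)$, and $h:=x-y\to0$. By semicontinuity, $u-v\ge M$ at every
limit point of $(t,x)$. Since $u_0\le v_0$, it follows that $t,s>0$ for small
$\varepsilon$.

Let $P=D\Phi(t,h)$ and
$$
U(z)=I^z(u_t-\lambda\langle\cdot\rangle)(x)-z\cdot P,\qquad
V(z)=I^zv_s(y)-z\cdot P.
$$
Maximality gives $U(z)-V(z')\le J^{z-z'}\Phi(t,\cdot)(h)$. Subtract the two
viscosity inequalities, with the same $\kappa$, and replace $a_s,b_s$ by
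$a_t,b_t$. We get
\begin{align*}
\frac\delta{T^2}+\partial_t\Phi
\le{}&\sup_{\pi,\pi'}\Big\{\int_{|z|\ge\kappa}\big(Ua_t(x,z)-Va_t(y,z)\big)d\nu
+\big(b_t(x)-b_t(y)\big)\cdot P\Big\}\\
&+N\lambda+\omega(|t-s|+|h|)+N_\varepsilon\kappa^{2-\alpha}
+N_{\varepsilon,\kappa}\,\omega(|t-s|),
\end{align*}
where $N=N(d,\alpha,K)$, and $N_\varepsilon$, $N_{\varepsilon,\kappa}$ do not depend
on $\iota$.

The drift term is at most $K\Phi$, because $|P|\le\Phi/R$. To the integral we apply
Proposition \ref{prop couple} with $\beta=7/8-\Lambda t$, after dividing $U$ and $V$
by $\varepsilon^{-1/16}e^{2\Lambda t}$. Here $\sigma_1$ and $\sigma_2$ are
$\sqrt{a_t(x,\cdot)}$ and $\sqrt{a_t(y,\cdot)}$, set to zero on $|z|<\kappa$. Since
$2-\log R\ge1$, the supremum is at most
$$
\Lambda(2-\log R)\Phi+N\varepsilon^{1/16}=\partial_t\Phi+N\varepsilon^{1/16}.
$$
For each $\varepsilon$ choose first $\kappa$ and then $\iota$ so that the last two
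error terms are below $\varepsilon$. Letting $\varepsilon\to0$ gives
$\delta T^{-2}\le N\lambda$, which is false for small $\lambda$. Theorem
\ref{thm comp} is proved.

\subsection{The counterexamples}
Fix a smooth function $g:\bR\to[1/2,4]$ with bounded derivatives of all orders and
$g(y)=2+y$ for $|y|\le1$.

\begin{proof}[Proof of Theorem \ref{thm ex}(i)]
Put $\delta=(\alpha-3/2)/3$. For a small $t_*\le1/4$ and $t<t_*$ let
$$
\xi=\xi(t)=\big(\delta(t_*-t)\big)^{-1/\delta},\qquad\text{so that}\quad
\dot\xi=\xi^{1+\delta}.
$$
Note that $\xi(0)\to\infty$ as $t_*\to0$. Let $Y$ be a random vector with a smooth
even density supported in the unit ball, and let $p_t$ be the density of
$$
Z_t=-\xi^{-1}\big(2\pi+\xi^{-1/2-\delta}Y^1,\,Y^2,\dots,Y^d\big).
$$
Then $5/\xi\le|Z_t|\le8/\xi$ and $p_t\le N\xi^{d+1/2+\delta}$. Define
$$
a_t(x,z)=\frac{\xi^{1+\delta}}{2\pi}\,g(x^1)\,|z|^{d+\alpha}p_t(z)\quad(t<t_*),
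\qquad a_t=0\quad(t\ge t_*).
$$
For every $l\ge0$ we have
$|D^la_t|\le N_l\xi^{3/2+2\delta-\alpha}=N_l\xi^{-\delta}$. Hence $a\le1$ when $t_*$ is
small, $\sqrt a$ is Lipschitz in $x$, and $a$ is uniformly continuous in $t$.

Let $S=\xi(t)(2+x^1)$. For $|x|\le1$ and $t<t_*$,
$$
\cK_te^{iS}=(2+x^1)\frac{\xi^{1+\delta}}{2\pi}
\big(2\pi i+E\cos(\xi^{-1/2-\delta}Y^1)-1\big)e^{iS}.
$$
The term with $2\pi i$ equals $\partial_te^{iS}$. Therefore
$|(\partial_t-\cK_t)\cos S|\le\xi^{-\delta}\le1$. Also
$0\le\cK_t|x|^2\le N\xi^{\delta-1}\le1/3$ for small $t_*$. With $B=3|x|^2+2t$, we
conclude that
\begin{equation}\label{classical}
(\partial_t-\cK_t)(\cos S-B)\le0\le(\partial_t-\cK_t)(\cos S+B)
\qquad(|x|\le1,\ t<t_*).
\end{equation}
Let $C^\pm=\cos S$ for $t<t_*$ and $C^\pm=\pm1$ for $t\ge t_*$, and put
\begin{equation}\label{uv}
u=\max(C^+-B,-1),\qquad v=\min(C^-+B,1).
\end{equation}

We check that $u$ is a subsolution; the argument for $v$ is symmetric. It is bounded
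and upper semicontinuous. At any point with $t<t_*$ it is touched from below,
globally in space, either by the constant $-1$ or by $\cos S-B$. In the latter case
$|x|<1$, so \eqref{classical} gives the required inequality. For $t>t_*$ the
operator vanishes and $u$ is nonincreasing in $t$. Finally, let $u-\varphi$ have a
local maximum at $(t_*,x)$. For $t<t_*$ choose $x_t$ with $\cos S(t,x_t)=1$ and
$|x_t-x|\le2\pi/\xi(t)=o(t_*-t)$. Then $u_t(x_t)\ge u_{t_*}(x)-o(t_*-t)$. The same
inequality follows for $\varphi$, so $\partial_t\varphi(t_*,x)\le0$, as required.

Choose $\psi\in C_0^\infty$ with $|\psi|\le1$ and $\psi=\cos S(0,\cdot)$ on the unit
ball. Then $u_0\le\psi\le v_0$, whereas
$$
u_{t_*}(0)\ge\tfrac12,\qquad v_{t_*}(0)\le-\tfrac12.
$$
So comparison fails.

Suppose that $w$ is a viscosity solution with $w_0=\psi$. On $[0,t']$, $t'<t_*$, the
jumps lie in a fixed annulus, so Theorem \ref{thm comp} applies there after a
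rescaling of time. Thus $u\le w\le v$ for $t<t_*$. Take $t_n\uparrow t_*$ and
$x_n^\pm\to0$ with $\cos S(t_n,x_n^\pm)=\pm1$. Then
$\liminf\pm w_{t_n}(x_n^\pm)\ge1/2$, which contradicts the continuity of $w$. For
$p>d$, a solution as in Theorem \ref{thm Lp} would be a classical solution, hence a
viscosity solution. So it does not exist either.

Now consider the operators $\cK_{t_*-t}$. On $[t_*-t_n,t_*]$ they have bounded jump
rates and Lipschitz drift. Let $X^{n,\pm}$ be the corresponding process started from
$x_n^\pm$, kept constant before time $t_*-t_n$. Apply Dynkin's formula and
\eqref{classical} up to the exit time from the unit ball. Outside that ball
$\cos S-B\le-1$ and $\cos S+B\ge1$. Hence
$$
\pm E\psi(X^{n,\pm}_{t_*})\ge1-B(t_n,x_n^\pm).
$$
These processes are martingales with bounded jumps whose predictable quadratic
variations are uniformly Lipschitz in time, so their laws are tight. For
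$\varphi\in C_0^\infty$ the function $\cK_t\varphi(x)$ is bounded and continuous.
Therefore every weak limit solves the martingale problem from the origin at time
zero. The limits of the two sequences give $E\psi(X_{t_*})\ge1/2$ and
$E\psi(X_{t_*})\le-1/2$ respectively, so they are different.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ex}(ii)]
Let $e=(0,0,1)$. Let $e_j=(1,0,0)$ for odd $j$ and $e_j=(0,1,0)$ for even $j$, and
put $n_j=2^jn_0$ with $n_0$ large. For $j\ge1$ choose a smooth function $\chi_j\ge0$
of integral one, supported in $(1-1/j,\,1-1/(j+1))$, with
$|\chi_j^{(l)}|\le N_lj^{2l+2}$. Set
$$
z_j=-\frac{2\pi}{n_j}e_j,\qquad
k_j(x)=\frac{n_{j+1}-n_{j-1}}{2\pi}\,\chi_j(x^3)\,g(x\cdot e_{j+1}).
$$
The stated series converge, because $|z_j|^\gamma n_j$ decays geometrically for
$\gamma>1$. Write $\cG=-D_3+\sum_jk_jJ^{z_j}$. For $x^3<1$ define
\begin{gather*}
\xi(x^3)=n_0e_0+n_1e_1+\sum_{j\ge1}(n_{j+1}-n_{j-1})\,e_{j+1}
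\int_{-\infty}^{x^3}\chi_j(y)\,dy,\\
S(x)=\xi(x^3)\cdot\big(x+(2,2,0)\big).
\end{gather*}
On the support of $\chi_j$ we have $\xi\cdot e_j=n_j$, so
$J^{z_j}e^{iS}=2\pi i\,e^{iS}$ there. For $|x^1|,|x^2|\le1$ and $x^3<1$ we also have
$D_3S=2\pi\sum_jk_j$. Hence $\cG\cos S=0$ on that set.

Let $B=3|x-te|^2+t/4$. For large $n_0$,
$$
(\partial_t-\cG)B=\tfrac14-3\sum_jk_j|z_j|^2\ge0.
$$
Let $C^\pm=\cos S$ for $x^3<1$ and $C^\pm=\pm1$ for $x^3\ge1$, and define $u,v$ by
\eqref{uv}. For $x^3<1$ the subsolution inequality follows by touching from below,
as in part (i). For $x^3\ge1$ all $k_j$ vanish, and the inequality to be checked is
$(\partial_t+D_3)\varphi\le0$. It is clear if $x^3>1$. If $x^3=1$, then for small
$s>0$ there is $y_s\perp e$ with $\cos S(x-se+y_s)=1$ and
$|y_s|\le2\pi/|\xi(1-s)|=o(s)$. Thus
$$
u_{t-s}(x-se+y_s)\ge u_t(x)-o(s),
$$
which gives the inequality. So $u$ is a subsolution, and in the same way $v$ is a
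supersolution.

At $t=0$ we have $u\le\cos S\le v$ for $x^3<1$, and $u=-1$, $v=1$ for $x^3\ge1$.
But $u_1(e)=3/4$ and $v_1(e)=-3/4$.
\end{proof}

\end{document}
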